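\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithmic,algorithm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\hz}{\widehat{\mathbf{z}}}
\newcommand{\bzt}{\boldsymbol{\zeta}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Near-Optimal Oracle Complexity of a Single-Loop Switching Subgradient Method for Non-Smooth Strongly Log-Concave Sampling}
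\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider sampling from the density on $\R^d$ proportional to $\exp(-f(\bx)-\frac{\mu}{2}\|\bx\|^2)$, where $f$ is convex and $M$-Lipschitz, may be non-smooth, and is accessed through its values and subgradients. The best known dimension-free oracle complexity for this problem is $\tilde O(M^2/\mu)$. We give a single-loop switching subgradient sampler that reaches total variation distance $\epsilon$ with $\tilde O(1+M/\sqrt{\mu})$ expected queries and needs no warm start. The hidden factors are logarithmic in $M/\sqrt\mu$ and $1/\epsilon$ and do not involve $d$. We also show that every randomized algorithm needs $\tilde\Omega(\min\{d,M/\sqrt\mu\})$ queries. The dimension-free complexity of the problem is therefore $\tilde\Theta(M/\sqrt\mu)$.
\end{abstract}

\section{Introduction}
Log-concave distributions with non-smooth potentials are common in statistics and machine learning. Two examples are Bayesian posteriors built from the hinge or absolute loss and the regularized exponential mechanism of differential privacy~\cite{GLL22}. We study the problem of sampling from
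\begin{equation}
\label{eq:target}
\pi(\bx)\propto\exp\Big(-f(\bx)-\frac{\mu}{2}\|\bx\|^2\Big),\qquad \bx\in\R^d,
\end{equation}
where $\mu>0$ and $f$ is convex and $M$-Lipschitz. An algorithm learns about $f$ by querying its value and a subgradient at points of its choice. The goal is a random point whose law is within total variation distance $\epsilon$ of $\pi$.

The only scale-free parameter of \eqref{eq:target} besides $d$ is $M/\sqrt\mu$. Gopi, Lee and Liu~\cite{GLL22} showed that $\tilde O(M^2/\mu)$ queries suffice in every dimension, and Fan, Yuan and Chen~\cite{FYC23} obtained the same dependence for Lipschitz potentials. This rate has a counterpart in optimization. Minimizing the potential in \eqref{eq:target} to a constant error takes $\Theta(M^2/\mu)$ queries in high dimension, and momentum does not help~\cite{NY83}. For smooth potentials there has been rapid recent progress on faster sampling~\cite{CCRZ26,CCLZ26,OAI26}. To our knowledge, however, it has remained open whether any first-order method improves on $M^2/\mu$ for \eqref{eq:target} with a dimension-free bound, and what the optimal exponent is.

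The \textbf{main contribution} of this paper is to answer both questions. We give a sampler that uses
\[
O\Big(\Big(1+\frac{M}{\sqrt\mu}\Big)\log^{3/2}\Big(\frac{2+M/\sqrt\mu}{\epsilon}\Big)\log\frac{2}{\epsilon}\Big)
\]
queries in expectation. It starts from the Gaussian factor of \eqref{eq:target} and makes one query and $O(d)$ arithmetic operations per iteration. We complement it with a lower bound of $\Omega(k/\log k)$ queries, where $k\asymp\min\{d,M/\sqrt\mu\}$. The sampler is thus optimal up to logarithmic factors whenever $d\geq M/\sqrt\mu$.

We take the idea of switching on feasibility from the switching subgradient (SSG) method analyzed by Huang and Lin~\cite{HL23}, which concerns constrained optimization. Their method takes a fixed step on the objective at nearly feasible points and a Polyak step on the constraint at other points. Linear growth of the constraint violation keeps the iterates nearly feasible. Both kinds of steps are then measured against one feasible comparison point that depends on the iterate. Our sampler and its analysis resemble this scheme. We move $f$ into an epigraph constraint, which leaves an objective whose Hamiltonian flow is explicit. The sampler follows this flow and, on finding itself infeasible, applies a Polyak step to its \emph{velocity}. The comparison point is supplied by an optimal transport map into the feasible set. By convexity, constraint steps have a favorable sign against this point whatever their size, so they do not slow down the flow.

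The \textbf{technical novelty} is a constraint step that needs only $\tilde O(M/\sqrt\mu)$ feasibility checks per unit of time, even far from equilibrium. An exact treatment of the constraint would have to locate every crossing of the boundary, and the usual ways of doing so cost a power of $d$. Our step has two regimes. A slow outward velocity is reflected with a probability proportional to its size. A fast one is removed and replaced by noise. We prove that the entropy dissipated in the second regime pays for the crossings that are noticed late.

\section{Related work}
Langevin algorithms for non-smooth potentials are analyzed in \cite{DMM19,CDJB20,Leh23}, with complexity polynomial in $d$ and $1/\epsilon$. The proximal sampler~\cite{LST21,CCSW22} gives a polylogarithmic dependence on $1/\epsilon$. Liang and Chen~\cite{LC22} applied it to \eqref{eq:target} with $\tilde O(dM^2/\mu)$ queries, and the factor $d$ was removed in \cite{GLL22,FYC23}. These methods move diffusively with steps of variance about $1/M^2$, which is the source of the quadratic rate. The algorithm of \cite{GLL22} also works with stochastic function values and on a convex domain. We use exact values and subgradients on $\R^d$. The recent bounds in \cite{CCRZ26,CCLZ26,OAI26} require a smooth potential. For convex bodies that contain the unit ball and have covariance at most $\kappa I$, Liu, Peng, Stepin and Tang~\cite{LPST26} obtain a square-root dependence on $\kappa$, namely $\tilde O(d^2\sqrt\kappa)$ membership queries from a warm start. Bounds of this kind are polynomial in $d$.

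In continuous time, kinetic dynamics are known to mix quadratically faster than diffusions on log-concave targets. This is shown in $L^2$ by Cao, Lu and Wang~\cite{CLW23}, and by Eberle and L\"orler~\cite{EL24} for dynamics reflected at the boundary of a convex domain. Entropy versions appear in \cite{Lu26,MW26,MSWW26}. The idea of pairing the velocity with the displacement of an optimal transport map, which we use in Proposition~\ref{prop:contraction}, comes from this work on entropy decay. These results describe ideal dynamics and do not bound the number of subgradient queries for \eqref{eq:target}.

Several components of our sampler have precedents. Reflecting the velocity in a gradient at random times is the mechanism of the bouncy particle sampler~\cite{PdW12,BVD18}. Its entropy decay is studied in \cite{MW26,LL26}, and \cite{MW26} identifies an obstruction to accelerating it. The boomerang sampler~\cite{BGKR20} combines such reflections with the harmonic flow, and forward event-chain methods~\cite{MDS20} resample the normal component of the velocity. Lifting a density to its epigraph is standard~\cite{Neal03,KV25}. The SSG method and the Polyak stepsize go back to \cite{Pol67,Pol69}. We borrow the switching idea of \cite{HL23}, but none of its theorems. Our lower bound adapts a classical counting argument from convex optimization~\cite{NY83,BGP17}.

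\section{Algorithm and lifted distribution}
\label{sec:alg}
We write $\|\cdot\|$ for the Euclidean norm, $t_+=\max\{t,0\}$, $t_-=\max\{-t,0\}$, and $\I(\cdot)$ for the indicator of an event. The integral of $h$ under a measure $\sigma$ is $\sigma[h]$, and a measure and its density share one symbol. The total variation distance $\TV$ takes values in $[0,1]$. For a probability measure $\sigma$ and a finite measure $m$, let $\KL(\sigma\|m)=\sigma[\ln(d\sigma/dm)]$. The standard Gaussian law on $\R^n$ is $\gamma_n$. The following is our only assumption.

\begin{assumption}
\label{assume}
The function $f:\R^d\to\R$ is convex and $M$-Lipschitz, and $M$ and $\mu$ are known. A query at $\bx$ returns $f(\bx)$ and $\bzt_f(\bx)\in\partial f(\bx)$, where $\bzt_f$ is a measurable selection.
\end{assumption}

We work with real arithmetic and exact Gaussian and exponential random variables. Replacing $\bx$ by $\sqrt\mu\,\bx$ turns $\mu$ into $1$ and $M$ into $M/\sqrt\mu$, so \emph{we take $\mu=1$} except when stating the main results. Given $\epsilon\in(0,1)$, set
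\begin{equation}
\label{eq:parameters}
\Gamma=\max\{2M,15\},\quad \beta=100\,\Gamma,\quad \ell=\ln\frac{32\Gamma^2}{\epsilon},\quad L=600\,\Gamma\sqrt\ell,\quad T=\lceil24\ell\rceil\Big\lceil\log_2\frac2\epsilon\Big\rceil.
\end{equation}

For $\bz=(\bx,u)\in\R^{d+1}$, define an objective function, a constraint function and a feasible set by
\[
F(\bz)=\tfrac12\|\bx\|^2+\Gamma u,\qquad g(\bz)=f(\bx)/\Gamma-u,\qquad \cS=\{\bz\mid g(\bz)\leq0\}.
\]
Minimizing $F$ over $\cS$ is equivalent to minimizing the potential in \eqref{eq:target}. The function $g$ is convex, and one query yields the subgradient $\bzt_g(\bz)=(\bzt_f(\bx)/\Gamma,-1)$, which satisfies
\begin{equation}
\label{eq:sharp}
1\leq\|\bzt_g(\bz)\|^2\leq5/4.
\end{equation}
Also, $g_+(\bz)$ is the vertical distance from $\bz$ to $\cS$. The sharpness that \cite{HL23} derives from a Slater-type condition therefore holds here automatically.

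We call $s=-\Gamma g(\bz)=\Gamma u-f(\bx)$ the \emph{slack}, and we introduce the distributions
\[
\nu(\bz)=\frac{1}{Z}e^{-F(\bz)-\beta g_+(\bz)},\qquad \nu_0(\bz)=\frac1{Z_0}e^{-F(\bz)}\I(\bz\in\cS),\qquad \Pi=\nu\otimes\gamma_{d+1}.
\]
Since $F+\beta g_+=f(\bx)+\frac12\|\bx\|^2+s+100s_-$, the variables $\bx$ and $s$ are independent under $\nu$. The law of $\bx$ is exactly $\pi$, and $s$ has the density
\[
p(s)=0.99\,e^{-s}\,\I(s\geq0)+0.99\,e^{99s}\,\I(s<0).
\]
The same change of variables gives
\begin{equation}
\label{eq:liftfacts}
Z/Z_0=100/99,\qquad \nu_0[g^2]=2/\Gamma^2,\qquad p[s^2]\leq2.
\end{equation}

The state of the sampler is a position $\bz$ and a velocity $\bv=(\bv_x,v_u)\in\R^{d+1}$. Objective steps follow the flow $\phi_t$ of $\dot\bz=\bv$, $\dot\bv=-\nabla F(\bz)$, which is
\[
\bx(t)=\bx\cos t+\bv_x\sin t,\qquad u(t)=u+tv_u-\Gamma t^2/2,\qquad \bv(t)=\dot\bz(t).
\]
This flow does not involve $f$. Constraint steps are triggered by the scaled outward speed
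\begin{equation}
\label{eq:omega}
\omega(\bz,\bv)=\frac{\beta}{L}\,\I(g(\bz)>0)\,\langle\bzt_g(\bz),\bv\rangle.
\end{equation}

\begin{algorithm}[t]
\caption{Switching Subgradient Sampler}
\label{alg}
\begin{algorithmic}[1]
\STATE {\bfseries Input:} $\Gamma$, $\beta$, $L$ and $T$ from \eqref{eq:parameters}.
\STATE {\bfseries Initialization:} draw $\bx\sim\gamma_d$, and set $k=0$ and $\texttt{refresh}=\texttt{true}$.
\WHILE{$k<T$}
\STATE Query $f(\bx)$ and $\bzt_f(\bx)$.
\STATE If \texttt{refresh}, draw $s\sim p$ and $\bv\sim\gamma_{d+1}$, and set $u=(f(\bx)+s)/\Gamma$.
\STATE Compute $\bzt_g=\bzt_g(\bz)$, $\omega=\omega(\bz,\bv)$ and $\eta=\langle\bzt_g,\bv\rangle/\|\bzt_g\|^2$.
\IF{$0<\omega\leq1$}
\STATE With probability $\omega$, replace $\bv$ by $\bv-2\eta\bzt_g$.
\ELSIF{$\omega>1$}
\STATE Draw $\xi\sim\gamma_1$ and replace $\bv$ by $\bv-\eta\bzt_g+\xi\,\bzt_g/\|\bzt_g\|$.
\ENDIF
\STATE Draw $\tau$ from the exponential law of rate $L$ and replace $(\bz,\bv)$ by $\phi_\tau(\bz,\bv)$.
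\STATE With probability $1/L$, set $\texttt{refresh}=\texttt{true}$ and increase $k$ by one. Otherwise set $\texttt{refresh}=\texttt{false}$.
\ENDWHILE
\STATE {\bfseries Output:} $\bx$.
\end{algorithmic}
\end{algorithm}

The method is stated in Algorithm~\ref{alg}. We refer to lines 6--11 as the \emph{constraint step} and to line 12 as the \emph{objective step}. At a feasible point $\omega=0$, and the constraint step does nothing. At an infeasible point, $\eta$ is the Polyak stepsize for the inequality $\langle\bzt_g,\bv\rangle\leq0$, which asks that the violation not grow. The iterations from one refreshment to the next form a \emph{round}. A round has $L$ iterations on average, and it acts on $\bx$ as a Markov kernel $P$. The output has law $\gamma_dP^T$.

\section{Upper bound}
\label{sec:upper}
We first analyze a single round. Suppose it starts from $\bx\sim\rho$ with $H:=\KL(\rho\|\pi)<\infty$. Let $\sigma_0$ be the law of $(\bz,\bv)$ just after the refreshment, so that $\KL(\sigma_0\|\Pi)=H$. Let $\sigma$ be the law of $(\bz,\bv)$ at the end of the round. By the chain rule,
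\begin{equation}
\label{eq:chain}
\KL(\sigma\|\Pi)=H'+H_s+H_v.
\end{equation}
Here $H'=\KL(\rho P\|\pi)$. The term $H_s$ is the average divergence from $p$ of the law of $s$ given $\bx$, and $H_v$ is the average divergence from $\gamma_{d+1}$ of the law of $\bv$ given $\bz$. We also set $\delta=e^{-9\ell/2}$.

Algorithm~\ref{alg} does not preserve $\Pi$ exactly. The first lemma shows that it almost never increases entropy, regardless of the size of $H$. It is proved in Section~\ref{sec:proof_entropy}.

\begin{lemma}
\label{lem:entropy}
Under Assumption~\ref{assume}, $H'+H_s+\frac12H_v\leq H+2L\delta$.
\end{lemma}

Any entropy that ends up in the slack or the velocity is thus lost by $\bx$. It remains to show that a constant fraction ends up there. The next lemma says that constraint steps can be ignored when we compare with a feasible point. Its proof is in Section~\ref{sec:proof_switch}.

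\begin{lemma}
\label{lem:switch}
Under Assumption~\ref{assume}, let $\hz:\R^{d+1}\to\cS$ be a smooth bounded map with a bounded Jacobian $\nabla\hz$, and let $\bw=\bz-\hz(\bz)$. Then
\[
\sigma\big[\langle\nabla F(\bz),\bw\rangle\big]\leq\sigma\big[\bv^\top(I-\nabla\hz(\bz))\bv-\langle\bv,\bw\rangle\big].
\]
\end{lemma}

The third lemma, also proved in Section~\ref{sec:proof_switch}, shows that the sampler stays close to the boundary of $\cS$ unless it is making progress.

\begin{lemma}
\label{lem:feasible}
Under Assumption~\ref{assume}, $\beta\sigma[g_+]\leq3H_s+2/99$ and $\sigma[g^2]\leq10H_v+4/\Gamma^2$.
\end{lemma}

Taking $\hz$ to be an optimal transport map into $\cS$ and combining the three lemmas gives a contraction up to a small constant. See Section~\ref{sec:proof_contraction} for the proof.

\begin{proposition}
\label{prop:contraction}
Under Assumption~\ref{assume}, every probability measure $\rho$ on $\R^d$ satisfies
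\[
\KL(\rho P\|\pi)\leq\frac{23}{24}\KL(\rho\|\pi)+\frac1{384}.
\]
\end{proposition}

The additive constant does not limit the accuracy. The proposition applies separately to the positive and negative parts of $\rho-\pi$, so a block of $O(\ell)$ rounds halves the total variation distance. This leads to our main theorem, whose proof is in Section~\ref{sec:proof_main}.

\begin{theorem}
\label{thm:upper}
Suppose Assumption~\ref{assume} holds and $\epsilon\in(0,1)$. Run Algorithm~\ref{alg} on the rescaled problem with the parameters \eqref{eq:parameters}. The law of its output, scaled back, is within total variation distance $\epsilon$ of $\pi$. The expected number of queries is
\[
TL=O\Big(\Big(1+\frac M{\sqrt\mu}\Big)\log^{3/2}\Big(\frac{2+M/\sqrt\mu}{\epsilon}\Big)\log\frac2\epsilon\Big),
\]
where the implied constant is absolute.
\end{theorem}

The improvement carries over to targets that are only log-concave. Applying the same reduction to \cite{GLL22} gives $\tilde O(M^2D^2/\epsilon)$ queries.

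\begin{corollary}
\label{cor}
Let $f$ be convex and $M$-Lipschitz, and let $\bar\pi\propto e^{-f}$ be a probability density with $\bar\pi[\|\bx\|^2]\leq D^2$ for a known $D$. Then $\tilde O(1+MD/\sqrt\epsilon)$ expected queries suffice to sample within total variation distance $\epsilon$ of $\bar\pi$.
\end{corollary}

\begin{remark}
\label{rem:opt}
Theorem~\ref{thm:upper} is consistent with the lower bounds for optimization. A sample from $\pi$ can have a potential gap of order $d$, so it does not minimize the potential to a constant error. For $d\geq M^2/\mu$, sampling from \eqref{eq:target} is quadratically cheaper than that minimization problem.
\end{remark}

\section{Lower bound}
\label{sec:lower}
We now allow any randomized adaptive algorithm, with unlimited computation between queries. The proof of the following theorem is in Section~\ref{sec:proof_lower}.

\begin{theorem}
\label{thm:lower}
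Let $k=\min\{d,\lfloor M/(5\sqrt\mu)\rfloor\}\geq1$. Suppose that, on every instance satisfying Assumption~\ref{assume}, an algorithm makes at most $q$ queries in expectation and has an output law within total variation distance $1/4$ of $\pi$. Then
\[
q\geq\frac{k-1}{5\log_2(2k)}.
\]
\end{theorem}

For $d\geq M/\sqrt\mu$ and $\epsilon\leq1/4$, Theorems~\ref{thm:upper} and~\ref{thm:lower} determine the oracle complexity of \eqref{eq:target} up to factors logarithmic in $M/\sqrt\mu$ and $1/\epsilon$.

\section{Conclusion}
The dimension-free first-order complexity of non-smooth strongly log-concave sampling is $\tilde\Theta(M/\sqrt\mu)$, the square root of the previous upper bound. It is attained by a single-loop method that switches between the flow of an explicit objective and Polyak steps on an epigraph constraint. Our bounds do not match when $d$ is much smaller than $M/\sqrt\mu$. We have not optimized the constants or the logarithmic factors, and we make no claim about practical performance.

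\newpage
\appendix
\section{Complexity analysis for the upper bound}
Throughout this section $\mu=1$, Assumption~\ref{assume} holds, and the notation is that of Sections~\ref{sec:alg} and~\ref{sec:upper}.

\subsection{Standard facts and preliminary estimates}
Besides the chain rule and the convexity of $\KL$, we use the following facts. For (F1)--(F3), see \cite{BLM13}.
\begin{itemize}
\item[(F1)] For probability measures $\sigma',m$ and a $\sigma'$-integrable function $h$, we have $\sigma'[h]\leq\KL(\sigma'\|m)+\ln m[e^h]$. Also, $\TV(\sigma',m)\leq\sqrt{\KL(\sigma'\|m)/2}$.
\item[(F2)] For a probability measure $\sigma'$, a finite measure $m$ and a Markov kernel $K$, we have $\KL(\sigma'K\|mK)\leq\KL(\sigma'\|m)$.
\item[(F3)] If $h$ is $M$-Lipschitz, then $\ln\gamma_d[e^{h-\gamma_d[h]}]\leq M^2/2$.
\item[(F4)] (Brenier and McCann; see \cite[Theorems 2.12 and 4.8]{Vil03}.) Let $m_1,m_2$ be probability densities on $\R^n$ with finite second moments, and let $m_2$ be supported on a compact convex set $C$. There is a convex function $\Phi:\R^n\to\R$ whose gradient takes values in $C$ and pushes $m_1$ forward to $m_2$. Let $A\succeq0$ be the density of the absolutely continuous part of the distributional Hessian of $\Phi$. Then $m_1(\bz)=m_2(\nabla\Phi(\bz))\det A(\bz)$ for $m_1$-almost every $\bz$.
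\end{itemize}

\paragraph{Parameters.} Let $n=\lceil24\ell\rceil$. Since $\ell\geq8$, we have $192\leq n\leq25\ell$ and $\ell^{5/2}\leq e^\ell$. Hence $n^2L\delta\leq375000\,\Gamma e^{-3\ell}\leq12\epsilon^3/\Gamma^5$, which gives
\begin{equation}
\label{eq:small}
n\sqrt{L\delta}\leq\epsilon/4\qquad\text{and}\qquad46L\delta\leq10^{-4}.
\end{equation}

\paragraph{One round.} Write $\by=(\bz,\bv)$. Let $Q$ and $R$ be the Markov kernels of the constraint step and the objective step, and let $\alpha=1/L$. The number of iterations in a round is geometric and independent of the other randomness. Therefore
\begin{equation}
\label{eq:round}
\sigma=\sum_{j\geq1}\alpha(1-\alpha)^{j-1}\sigma_0(QR)^j,\qquad\text{and so}\qquad \sigma=\big(\alpha\sigma_0+(1-\alpha)\sigma\big)QR.
\end{equation}

All of these laws have finite second moments. For $\sigma_0$, this follows from $H<\infty$, (F1) and the Gaussian tails of $\pi$. In one iteration, $(\|\bx\|^2+\|\bv\|^2)^{1/2}$ grows by at most $|\xi|+\Gamma\tau$. During the objective step, $|u|$ grows by at most $\tau\|\bv\|+\Gamma\tau^2/2$. The variables $\xi$ and $\tau$ and the number of iterations have moments of all orders and are independent of the initial state, so the claim follows.

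\paragraph{Objective steps.} Let $h$ be measurable with at most quadratic growth, and let $\tau$ be exponential with rate $L$. By Fubini's theorem,
\begin{equation}
\label{eq:flight}
L\,\E\int_0^\tau h(\phi_t\by)\,dt=\int_0^\infty Le^{-Lt}h(\phi_t\by)\,dt=\E\,h(\phi_\tau\by).
\end{equation}
Next, let $W$ be a convex Lipschitz function and $\bz(t)$ a smooth curve. Then $W(\bz(t))$ is locally Lipschitz in $t$. At each point of differentiability its derivative is $\langle\bzt,\dot\bz(t)\rangle$ for every $\bzt\in\partial W(\bz(t))$, as one sees by applying the subgradient inequality on both sides of $t$. Along every trajectory of $\phi$, we thus have for almost every $t$ that
\begin{equation}
\label{eq:chainrule}
\frac{d}{dt}g=\langle\bzt_g,\bv\rangle\qquad\text{and}\qquad\frac d{dt}(\beta g_+)=L\omega.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:entropy}}
\label{sec:proof_entropy}
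Define $r=(\omega-1)_+$ and the modified entropy
\[
\cE(\sigma')=\KL(\sigma'\|\Pi)-\sigma'[r]=\KL(\sigma'\|e^r\Pi).
\]
Fix $\bz$ and let $\bv\sim\gamma_{d+1}$. By \eqref{eq:parameters} and \eqref{eq:sharp}, $\omega$ is a centered Gaussian variable with variance at most $1/(9\ell)$. Since $9\ell\geq2$,
\begin{equation}
\label{eq:tail}
\gamma_{d+1}\big[e^{2r}\I(\omega>1)\big]\leq\gamma_{d+1}\big[e^{9\ell(\omega-1)}\big]\leq e^{9\ell/2-9\ell}=\delta.
\end{equation}
In particular, $e^r\Pi$ is a finite measure. The main step is a bound for one iteration.

\begin{lemma}
\label{lem:oneiteration}
If $\sigma'$ has finite second moments and $\KL(\sigma'\|\Pi)<\infty$, then $\cE(\sigma'QR)\leq\cE(\sigma')+\delta$.
\end{lemma}

\begin{proof}
\emph{Constraint step.} We compute the density $\vartheta$ of $(e^r\Pi)Q$ with respect to $\Pi$. The kernel $Q$ does not change $\bz$. If $g(\bz)\leq0$, it does nothing, so $\vartheta=1$ and $\omega=r=0$.

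Suppose $g(\bz)>0$. Then $Q$ changes only the component of $\bv$ along $\bzt_g$, and $\omega$ is a positive multiple of this component. Under $e^r\gamma_{d+1}$, the other components are standard Gaussian and independent of it. There are two transfers of mass.
\begin{itemize}
\item From each velocity with $0<\omega\leq1$, a fraction $\omega$ of the mass moves to the mirror velocity, which has the same Gaussian density.
\item All the mass on $\{\omega>1\}$ is redistributed according to $\gamma_{d+1}$. This mass is $c(\bz):=\gamma_{d+1}[e^r\I(\omega>1)]$, and $0<c(\bz)\leq\delta$ by \eqref{eq:tail}.
\end{itemize}
It follows that
\[
\vartheta=c(\bz)+\begin{cases}0&\text{if }\omega>1,\\ 1-\omega&\text{if }|\omega|\leq1,\\ 1&\text{if }\omega<-1.\end{cases}
\]
Thus $\vartheta$ is bounded, and at every state
\begin{equation}
\label{eq:vartheta}
0<\vartheta\leq1-\omega+r+\delta.
\end{equation}
Moreover, (F2) gives
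\begin{equation}
\label{eq:dpi}
\KL(\sigma'Q\|\vartheta\Pi)\leq\cE(\sigma').
\end{equation}

\emph{Objective step.} Let $\by_0\sim\sigma'Q$ and $\by=\phi_\tau\by_0$, and let $h$ be the density of $\sigma'Q$ with respect to $\Pi$. The flow preserves Lebesgue measure, so the pair $(\by,\tau)$ has the density
\[
J(\by,\tau)=h(\by_0)\,\Pi(\by_0)\,Le^{-L\tau},\qquad\text{where }\by_0=\phi_{-\tau}\by.
\]
We compare it with
\[
J'(\by,\tau)=\Pi(\by)\,L\vartheta(\by_0)\exp\Big(-L\int_0^\tau\vartheta(\phi_{-t}\by)\,dt\Big).
\]
The factor that multiplies $\Pi(\by)$ is the derivative in $\tau$ of $-\exp(-L\int_0^\tau\vartheta(\phi_{-t}\by)dt)$. Hence $\int_0^\infty J'(\by,\tau)\,d\tau\leq\Pi(\by)$. Applying (F2) to the projection onto $\by$ yields
\begin{equation}
\label{eq:marginal}
\KL(\sigma'QR\|\Pi)\leq\KL(J\|J').
\end{equation}

The flow conserves $F(\bz)+\frac12\|\bv\|^2$. By \eqref{eq:chainrule}, we therefore have $\ln(\Pi(\by_0)/\Pi(\by))=L\int_0^\tau\omega(\phi_t\by_0)\,dt$. Together with \eqref{eq:vartheta}, this gives
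\[
\ln\frac J{J'}=\ln\frac{h(\by_0)}{\vartheta(\by_0)}+L\int_0^\tau(\omega+\vartheta-1)(\phi_t\by_0)\,dt\leq\ln\frac{h(\by_0)}{\vartheta(\by_0)}+L\int_0^\tau(r+\delta)(\phi_t\by_0)\,dt.
\]
Take expectations under $J$ and use \eqref{eq:flight}, \eqref{eq:dpi} and \eqref{eq:marginal}. We obtain
\[
\KL(\sigma'QR\|\Pi)\leq\cE(\sigma')+(\sigma'QR)[r]+\delta.
\]
The term $(\sigma'QR)[r]$ is finite because $r$ grows at most linearly. Subtracting it proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Since $r\geq0$, we have $\cE(\sigma_0)\leq H$. By Lemma~\ref{lem:oneiteration} and induction, $\cE(\sigma_0(QR)^j)\leq H+j\delta$. The weights in \eqref{eq:round} have mean $L$, so convexity of $\KL$ gives $\cE(\sigma)\leq H+L\delta$. In particular, every term in \eqref{eq:chain} is finite.

By \eqref{eq:tail}, $\gamma_{d+1}[e^{2r}]\leq1+\delta$ for every $\bz$. Applying (F1) to the law of $\bv$ given $\bz$ and averaging over $\bz$, we get $2\sigma[r]\leq H_v+\delta$. Hence
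\[
H'+H_s+\tfrac12H_v\leq\cE(\sigma)+\delta/2\leq H+2L\delta.\qedhere
\]
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:switch} and~\ref{lem:feasible}}
\label{sec:proof_switch}
Both proofs use the following inequality.

\begin{lemma}
\label{lem:test}
Let $\psi(\by)$ be absolutely continuous along the trajectories of $\phi$, with derivative $\dot\psi(\phi_t\by)$ for almost every $t$. Suppose $\psi$ and $\dot\psi$ grow at most quadratically and $Q\psi\leq\psi$. Then $\sigma[\psi]-\sigma_0[\psi]\leq\sigma[\dot\psi]$.
\end{lemma}

\begin{proof}
By \eqref{eq:flight}, $R\psi-\psi=\alpha R\dot\psi$. Integrate this identity against $(\alpha\sigma_0+(1-\alpha)\sigma)Q$ and use \eqref{eq:round}. This gives
\[
\alpha\sigma[\dot\psi]=\sigma[\psi]-\big(\alpha\sigma_0+(1-\alpha)\sigma\big)[Q\psi]\geq\sigma[\psi]-\alpha\sigma_0[\psi]-(1-\alpha)\sigma[\psi].
\]
Dividing by $\alpha$ completes the proof.
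\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Let $\psi=\langle\bv,\bw\rangle$. The mean change of $\bv$ in a constraint step is $-\lambda\bzt_g$. Here $\lambda=2\omega\eta$ if $0<\omega\leq1$, $\lambda=\eta$ if $\omega>1$, and $\lambda=0$ otherwise. Thus $\lambda\geq0$, and $\lambda>0$ only if $g(\bz)>0$. In that case, the convexity of $g$ and the feasibility of $\hz(\bz)$ imply
\[
\langle\bzt_g,\bw\rangle\geq g(\bz)-g(\hz(\bz))>0.
\]
It follows that $Q\psi-\psi=-\lambda\langle\bzt_g,\bw\rangle\leq0$. Along the flow,
\[
\dot\psi=\bv^\top(I-\nabla\hz(\bz))\bv-\langle\nabla F(\bz),\bw\rangle.
\]
Finally, $\sigma_0[\psi]=0$, because under $\sigma_0$ the velocity is centered and independent of $\bz$. The claim now follows from Lemma~\ref{lem:test}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:feasible}]
We have $\beta g_+=100s_-$ and $p[\exp(\frac{99}2s_-)]=0.99+0.02=1.01$. Applying (F1) to the law of $s$ given $\bx$ gives $\frac{99}2\sigma[s_-]\leq H_s+0.01$. This implies the first inequality.

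For the second, let $\bar\bv(\bz)$ be the mean of $\bv$ given $\bz$ under $\sigma$. Applying (F1) to the law of $\bv$ given $\bz$, with $h=\langle\bar\bv(\bz),\bv\rangle$, shows that $\sigma[\|\bar\bv\|^2]\leq2H_v$. Now take $\psi=g^2$ in Lemma~\ref{lem:test}. Here $Q\psi=\psi$, and $\dot\psi=2g\langle\bzt_g,\bv\rangle$ by \eqref{eq:chainrule}. Using \eqref{eq:sharp},
\[
\sigma[g^2]-\sigma_0[g^2]\leq2\sigma\big[g\langle\bzt_g,\bar\bv\rangle\big]\leq\tfrac12\sigma[g^2]+2\cdot\tfrac54\,\sigma[\|\bar\bv\|^2]\leq\tfrac12\sigma[g^2]+5H_v.
\]
By \eqref{eq:liftfacts}, $\sigma_0[g^2]\leq2/\Gamma^2$. Rearranging gives the second inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:contraction}}
\label{sec:proof_contraction}
We may assume $H<\infty$. Let $\sigma^z$ be the law of $\bz$ under $\sigma$. By Lemma~\ref{lem:entropy}, $\KL(\sigma^z\|\nu)=H'+H_s$ is finite, so $\sigma^z$ has a density.

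\emph{The comparison point.} For large $b$, let $C_b=\{\bz\in\cS\mid\|\bz\|\leq b\}$ and $\nu_b=e^{-F}\I(\bz\in C_b)/Z_b$, where $Z_b$ is the normalizing constant. Apply (F4) with $m_1=\sigma^z$ and $m_2=\nu_b$. Write $\hz=\nabla\Phi$ and $\bw=\bz-\hz(\bz)=(\bw_x,w_u)$.

Let $\hz_j$ be the convolution of $\hz$ with a standard mollifier of radius $1/j$, and let $\bw_j=\bz-\hz_j(\bz)$. Since $C_b$ is compact and convex, $\hz_j$ takes values in $C_b$ and satisfies the hypotheses of Lemma~\ref{lem:switch}. Its Jacobian $A_j$ is symmetric and positive semidefinite. By the Lebesgue differentiation theorem for measures, $\hz_j\to\hz$ and $A_j\to A$ almost everywhere.

\emph{The velocity terms.} Let $B_j=(I+A_j)/2\succeq I/2$. For fixed $\bz$, a Gaussian integral gives
\begin{align*}
\ln\gamma_{d+1}\Big[\exp\Big(\tfrac14\big(\bv^\top(I-A_j)\bv-\langle\bv,\bw_j\rangle\big)\Big)\Big]
&=-\tfrac12\ln\det B_j+\tfrac1{32}\bw_j^\top B_j^{-1}\bw_j\\
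&\leq-\tfrac12\ln\det B_j+\tfrac1{16}\|\bw_j\|^2.
\end{align*}
Apply (F1) to the law of $\bv$ given $\bz$, multiply by four, and combine the result with Lemma~\ref{lem:switch}. We get
\[
\sigma\big[\langle\nabla F,\bw_j\rangle\big]+2\sigma[\ln\det B_j]\leq4H_v+\tfrac14\sigma[\|\bw_j\|^2].
\]
Let $j\to\infty$. The terms involving $\bw_j$ converge by dominated convergence. Fatou's lemma applies to $\ln\det B_j$, which is bounded below uniformly in $j$. The inequality $(1+t)^2/4\geq t$, applied to the eigenvalues of $A$, gives $2\ln\det((I+A)/2)\geq\ln\det A$. Therefore
\begin{equation}
\label{eq:velocity}
\sigma\big[\langle\nabla F,\bw\rangle+\ln\det A\big]\leq4H_v+\tfrac14\sigma[\|\bw\|^2].
\end{equation}

\emph{The position terms.} By (F4), we have $\ln\sigma^z(\bz)=-F(\hz)-\ln Z_b+\ln\det A$ almost surely under $\sigma^z$. In particular, $\ln\det A$ is $\sigma$-integrable, and
\[
H'+H_s=\KL(\sigma^z\|\nu)=\sigma\big[F(\bz)-F(\hz)+\ln\det A\big]+\beta\sigma[g_+]+\ln(Z/Z_b).
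\]
The definition of $F$ gives $F(\bz)-F(\hz)=\langle\nabla F(\bz),\bw\rangle-\frac12\|\bw_x\|^2$. Substituting this and \eqref{eq:velocity} yields
\begin{equation}
\label{eq:main}
H'+H_s\leq4H_v+\tfrac14\sigma\big[w_u^2-\|\bw_x\|^2\big]+\beta\sigma[g_+]+\ln(Z/Z_b).
\end{equation}
Recall that $u=f(\bx)/\Gamma-g(\bz)$ and $M/\Gamma\leq1/2$. Hence $|w_u|\leq\frac12\|\bw_x\|+|g(\bz)|+|g(\hz)|$, and so
\[
w_u^2-\|\bw_x\|^2\leq3g(\bz)^2+3g(\hz)^2.
\]
Moreover, $\sigma[g(\hz)^2]=\nu_b[g^2]$. As $b\to\infty$, monotone convergence and \eqref{eq:liftfacts} give $\nu_b[g^2]\to2/\Gamma^2$ and $\ln(Z/Z_b)\to\ln(100/99)\leq1/99$.

\emph{Combining the estimates.} Insert these bounds and Lemma~\ref{lem:feasible} into \eqref{eq:main}. We obtain
\[
H'+H_s\leq4H_v+\frac34\Big(10H_v+\frac6{\Gamma^2}\Big)+3H_s+\frac1{33}.
\]
Since $\Gamma\geq15$, this inequality and Lemma~\ref{lem:entropy} imply
\[
H'\leq23\Big(H_s+\frac12H_v\Big)+\frac1{50}+\frac1{33}\leq23(H-H')+46L\delta+\frac1{50}+\frac1{33}.
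\]
By \eqref{eq:small}, the last three terms sum to less than $1/16$. Thus $24H'\leq23H+1/16$, as claimed. \qed

\subsection{Proofs of Theorem~\ref{thm:upper} and Corollary~\ref{cor}}
\label{sec:proof_main}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
There are $T$ rounds, each with $L$ queries in expectation. It remains to bound the error. Recall that $n=\lceil24\ell\rceil$. We first record three estimates.

First, $\KL(\gamma_d\|\pi)=\gamma_d[f]+\ln\gamma_d[e^{-f}]\leq M^2/2\leq\Gamma^2/8$ by (F3). Since $\Gamma^2/8\geq1/16$, Proposition~\ref{prop:contraction} gives
\begin{equation}
\label{eq:uniform}
\KL(\gamma_dP^j\|\pi)\leq\Gamma^2/8\qquad\text{for all }j\geq0.
\end{equation}

Second, Lemma~\ref{lem:entropy} with $\rho=\pi$ gives $\KL(\pi P\|\pi)\leq2L\delta$. By (F1), the triangle inequality and \eqref{eq:small},
\begin{equation}
\label{eq:invariance}
\TV(\pi P^n,\pi)\leq n\sqrt{L\delta}\leq\epsilon/4.
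\end{equation}

Third, $(23/24)^n\leq e^{-\ell}=\epsilon/(32\Gamma^2)$. Iterating Proposition~\ref{prop:contraction} and applying (F1) shows that
\begin{equation}
\label{eq:block}
\KL(\rho'\|\pi)\leq\frac{2\Gamma^2}\epsilon\quad\Longrightarrow\quad\KL(\rho'P^n\|\pi)\leq\frac1{16}+\frac1{16}\quad\Longrightarrow\quad\TV(\rho'P^n,\pi)\leq\frac14.
\end{equation}

Now let $\rho=\gamma_dP^{jn}$ and $t_j=\TV(\rho,\pi)$, and suppose $t_j\geq\epsilon/2$. Let $h=d\rho/d\pi$ and define the probability measures $\rho_\pm=(h-1)_\pm\,\pi/t_j$, so that $\rho-\pi=t_j(\rho_+-\rho_-)$. Since $(h-1)_-\leq1$, we have $\KL(\rho_-\|\pi)\leq\ln(1/t_j)$. Since $(h-1)_+\leq h$ and $h\ln h\geq-1$, \eqref{eq:uniform} gives
\[
\KL(\rho_+\|\pi)\leq\ln\frac1{t_j}+\frac{\pi[h\ln h\;\I(h>1)]}{t_j}\leq\ln\frac1{t_j}+\frac{\Gamma^2/8+1}{t_j}\leq\frac{\Gamma^2}{t_j}.
\]
Both $\rho_+$ and $\rho_-$ therefore satisfy the hypothesis of \eqref{eq:block}, and
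\[
\TV(\rho P^n,\pi P^n)=t_j\,\TV(\rho_+P^n,\rho_-P^n)\leq t_j/2.
\]
If instead $t_j<\epsilon/2$, then $\TV(\rho P^n,\pi P^n)\leq t_j<\epsilon/2$. In both cases, \eqref{eq:invariance} yields
\[
t_{j+1}\leq\max\{t_j/2,\epsilon/2\}+\epsilon/4.
\]
By induction, $t_j\leq\epsilon/2+\max\{2^{-j},\epsilon/4\}$. For $j=\lceil\log_2(2/\epsilon)\rceil$ we have $jn=T$ and $t_j\leq\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $\mu=\epsilon/D^2$ and let $\pi$ be as in \eqref{eq:target}. Then $\pi\geq\bar\pi\,e^{-\mu\|\bx\|^2/2}$, because the right-hand side is proportional to $\pi$ and has mass at most one. Hence
\[
\TV(\bar\pi,\pi)\leq\bar\pi\big[1-e^{-\mu\|\bx\|^2/2}\big]\leq\mu D^2/2=\epsilon/2.
\]
Now apply Theorem~\ref{thm:upper} with accuracy $\epsilon/2$.
\end{proof}

\section{Complexity analysis for the lower bound}
\label{sec:proof_lower}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
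After rescaling, $\mu=1$ and $M\geq5k$. For $\theta\in\{-1,1\}^k$, define
\[
f_\theta(\bx)=M\max_{i\leq k}\theta_ix_i,\qquad \mathcal A_\theta=\{\bx\in\R^d\mid\theta_ix_i<0\text{ for all }i\leq k\}.
\]
Each $f_\theta$ is convex and $M$-Lipschitz, and the sets $\mathcal A_\theta$ are disjoint. Let the oracle return the subgradient $M\theta_i\mathbf e_i$, where $i$ is the smallest maximizing index and $\mathbf e_i$ is the $i$th coordinate vector. Given the query point, both the value and the subgradient are determined by the pair $(i,\theta_i)$. A query therefore has at most $2k$ possible answers.

Let $\pi_\theta$ be the target \eqref{eq:target} for $f_\theta$. Outside $\mathcal A_\theta$ we have $f_\theta\geq0$. On the set where $\theta_ix_i\leq-1$ for all $i\leq k$, we have $f_\theta\leq-M$. This set has Gaussian measure at least $e^{-2k}$, because a standard normal variable is below $-1$ with probability greater than $e^{-2}$. It follows that
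\[
\pi_\theta(\R^d\setminus\mathcal A_\theta)\leq\frac1{\gamma_d[e^{-f_\theta}]}\leq e^{2k-M}\leq e^{-3}<\frac1{20}.
\]
On the instance $f_\theta$, the output thus lies in $\mathcal A_\theta$ with probability at least $1-1/20-1/4=7/10$. By Markov's inequality, with probability at least $1/2$ it lies in $\mathcal A_\theta$ and at most $5q$ queries are made.

Averaging over $\theta$, we can fix the random seed so that this event holds for at least $2^{k-1}$ vectors $\theta$. With the seed fixed, the algorithm is a decision tree in which every node has at most $2k$ children. The tree has at most $(2k)^{5q}$ leaves of depth at most $5q$, and the output at each leaf lies in at most one set $\mathcal A_\theta$. Hence $(2k)^{5q}\geq2^{k-1}$, which is the claimed bound.
\end{proof}

\end{document}
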